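\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{defn}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\p}{\partial}
\newcommand{\g}{\gamma}
\newcommand{\vp}{\varphi}
\newcommand{\lam}{\lambda}
\newcommand{\e}{\epsilon}
\newcommand{\dn}{\,d'}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\title{Green's function asymptotics at the spectral edges of periodic elliptic operators. Arbitrary and generic edges.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kuchment and Raich found the leading term of the Green's function of a periodic elliptic operator in dimension $d\geq3$ at a spectral edge that is attained by one band, at one quasimomentum, with a non-degenerate Hessian. We prove that, for any metric and any periodic magnetic potential, all edges have these properties unless the electric potential lies on one of countably many analytic hypersurfaces. Without a magnetic field, uniqueness of the quasimomentum is understood up to sign. The same argument shows that generic band functions are Morse functions away from band crossings. For an arbitrary edge, we give a necessary and sufficient condition for the Green's function to decay like the Newtonian potential, and obtain a complete asymptotic expansion under this condition.
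\end{abstract}

\section{Introduction}

Consider in $\R^d$ the operator
\begin{equation}\label{E:L}
L(x,D)=(D+b(x))\cdot a(x)(D+b(x))+c(x),\qquad D=-i\nabla .
\end{equation}
The matrix $a$, the vector $b$ and the function $c$ are real, smooth and \textbf{$\Z^d$-periodic}, and $a(x)$ is symmetric and positive definite. Then $L$ is self-adjoint in $L^2(\R^d)$ with the domain $H^2(\R^d)$. We call $L$ \textbf{magnetic} if the form $b\cdot dx$ is not closed. Otherwise a gauge transformation removes $b$, and so \emph{for non-magnetic operators we always take $b=0$}.

Put $\T=\R^d/\Z^d$ and $\T^*=\R^d/2\pi\Z^d$. For a \textbf{quasimomentum} $k\in\R^d$, let $L(k)=L(x,D+k)$ act in $L^2(\T)$. Its eigenvalues $\lam_1(k)\leq\lam_2(k)\leq\dots$ are the \textbf{band functions}. They are continuous on $\T^*$, and $\sigma(L)$ is the union of their ranges \cite{Ku}.

A point $E\in\sigma(L)$ is a \textbf{spectral edge} if, for a sign $s=\pm1$ and some $\delta>0$, the operator $s(L-E)$ has no spectrum in $(-\delta,0)$. We fix such a sign and write
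\[
F=\{k\in\T^*:E\in\sigma(L(k))\},\qquad R_\e=(L-E+s\e)^{-1},\quad 0<\e<\delta/2 .
\]
We say that the \textbf{Green's function} at $E$ exists if $(R_\e f_1,f_2)$ converges as $\e\to0$ for all $f_1,f_2\in L^2_{comp}(\R^d)$. It is then the Schwartz kernel $G(x,y)$ of the limit operator. By ellipticity, it is smooth for $x\neq y$.

At the bottom of the spectrum, the behavior of $G$ at infinity was found in \cite{Ba,MT}. Internal edges were first treated in dimension $d\geq3$ by Kuchment and Raich \cite{KR}, under the following hypothesis.

\medskip\noindent{\bf Assumption A}
{\em\begin{description}
\item[A1, A2] Exactly one band function $\lam$ takes the value $E$.
\item[A3] The set $F$ consists of one point $k_0$.
\item[A4] The matrix $H=s\nabla_k^2\lam(k_0)$ is positive definite.
\end{description}}

\noindent Let $\psi=e^{ik_0\cdot x}\vp$, where $\vp$ is a normalized eigenfunction of $L(k_0)$ with the eigenvalue $E$. The main theorem of \cite{KR} says that $G$ exists and
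\begin{equation}\label{E:KR}
G(x,y)=g_H(x-y)\,\psi(x)\overline{\psi(y)}+O(|x-y|^{1-d})
\end{equation}
as $|x-y|\to\infty$, where
\[
g_H(z)=\frac{s\,\Gamma(\frac d2-1)}{2\pi^{d/2}\sqrt{\det H}\,|H^{-1/2}z|^{d-2}} .
\]
If $F$ consists of finitely many such points, their contributions add up. The result was extended to the interior of a gap in \cite{KKR} and to abelian coverings in \cite{Kha}, in both cases under Assumption A.

How often the assumption holds is an old question; see \cite[Conjecture 5.25]{Ku}. Klopp and Ralston \cite{KlR} proved that A1 and A2 are generic for Schr\"odinger operators. For $d=2$, Colin de Verdi\`ere \cite{CdV} obtained the Morse property for finitely many bands of small generic potentials, Filonov and Kachkovskiy \cite{FK} showed that $F$ is finite, and Parnovski and Shterenberg \cite{PS} removed degeneracies by perturbations with larger periods. The strongest result we know of is the recent theorem of Tao and Yang \cite{TY}. It states that for $V$ in a residual subset of $L^\infty(\T)$, each gap edge of $-\Delta+V$ is attained by one band, at finitely many points, with definite Hessians. That theorem does not bound the number of these points, so it does not give A3, and it does not cover variable $a$ or magnetic $b$.

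Our aim is to dispense with Assumption A as a hypothesis, in the whole class \eqref{E:L}. We begin with arbitrary edges.

\begin{defn}
An edge $E$ is \textbf{elliptic} if $F$ is finite and, for some $c_0>0$ and all $k\in\T^*$,
\[
\dist(E,\sigma(L(k)))\geq c_0\dist(k,F)^2 .
\]
\end{defn}

Several bands may meet at an elliptic edge, and they need not be twice differentiable there. For $k_\nu\in F$, let the row $\Phi_\nu(x)$ consist of an orthonormal basis of $\ker(L(k_\nu)-E)$. The role of the Hessian passes to the \textbf{effective Hamiltonian} $h_\nu(\xi)$, a Hermitian matrix of quadratic forms defined in \eqref{E:h} below (compare the spectral germ of \cite{BS}). For a simple eigenvalue it equals $\frac s2\,\xi\cdot H\xi$.

\begin{theorem}\label{T:every}
Let $d\geq3$, and let $E$ be any spectral edge of an operator \eqref{E:L}.
\begin{enumerate}
\item The Green's function exists and is $O(|x-y|^{2-d})$ as $|x-y|\to\infty$ if and only if the edge is elliptic. It is never $o(|x-y|^{2-d})$.
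\item At an elliptic edge, for every $N\geq1$,
\begin{equation}\label{E:full}
G(x,y)=\sum_{k_\nu\in F}e^{ik_\nu\cdot(x-y)}\sum_{n=0}^{N-1}G_{\nu,n}(x,y;x-y)+r_N(x,y),
\end{equation}
where $r_N$ and all its derivatives are $O(|x-y|^{2-d-N})$. The function $G_{\nu,n}(x,y;z)$ is smooth on $\T\times\T\times(\R^d\setminus0)$ and positively homogeneous of degree $2-d-n$ in $z$. The leading coefficient is
\[
G_{\nu,0}(x,y;z)=\Phi_\nu(x)\,g_\nu(z)\,\Phi_\nu(y)^*,
\]
where $g_\nu$ is the inverse Fourier transform of $h_\nu(\xi)^{-1}$.
\end{enumerate}
\end{theorem}

Next we fix $L$ and add to it a potential $V$ from the real Banach space $X=C(\T,\R)$.

\begin{defn}
A subset of $X$ is \textbf{thin} if it is covered by countably many analytic hypersurfaces $\{V\in U: u(V)=0,\ du(V)\neq0\}$, where $U\subset X$ is open and $u:U\to\R$ is real analytic.
\end{defn}

A thin set meets $C^\infty(\T,\R)$ in a meager set. It also has probability zero for random Fourier series with independent, absolutely continuous coefficients (see Section \ref{SS:thin}). Our main result is the following.

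\begin{theorem}\label{T:main}
Let $d\geq3$. For every operator \eqref{E:L} there is a thin set such that, for each smooth $V$ outside it, \emph{every} spectral edge of $L+V$ has the following properties.
\begin{enumerate}
\item If $L$ is magnetic, then $F$ is a single point $k_0$. If $b=0$, then $F=\{k_0,-k_0\}$, where the two points may coincide in $\T^*$. In both cases A1, A2 and A4 hold.
\item The Green's function exists and has the expansion \eqref{E:full}. It satisfies \eqref{E:KR} if $F$ is one point, and otherwise
\[
G(x,y)=2g_H(x-y)\re\big(\psi(x)\overline{\psi(y)}\big)+O(|x-y|^{1-d}).
\]
\end{enumerate}
\end{theorem}

When $b=0$, complex conjugation gives $F=-F$, so the description of $F$ is the best possible. We derive it from a statement about the entire dispersion relation. Let $E$ be any eigenvalue of $L(k)+V$, with the eigenprojector $P$. We call $(k,E)$ a \textbf{stationary point} if $P\,\nabla_kL(k)\,P=0$. For a simple eigenvalue, this means that $k$ is a critical point of the band function. All points over a spectral edge are stationary (Lemma \ref{L:edge}).

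\begin{theorem}\label{T:morse}
Let $d\geq1$. For every operator \eqref{E:L} and all $V\in X$ outside a thin set, the following hold for $L+V$.
\begin{enumerate}
\item At each stationary point the eigenvalue is simple.
\item At each stationary point the Hessian of the band function is non-degenerate.
\item If $(k,E)$ and $(k',E)$ are stationary and $k\neq k'$ in $\T^*$, then $b=0$ and $k'=-k$.
\end{enumerate}
\end{theorem}

The idea behind Theorem \ref{T:morse} is as follows. A coincidence that occurs on a set which is not thin must persist along an analytic family over an open set of potentials, and can then be differentiated in $V$. The first variation of a Bloch eigenvalue is the density $|\psi|^2$, which carries no direct information on the phase of $\psi$. The main new point (Proposition \ref{P:response}) is that the \emph{second} variation, tested on rapidly oscillating potentials, determines the current of $\psi$ up to sign. This gives the uniqueness of the quasimomentum. It also shows that a persistent degenerate critical point can only occur when $b=0$ and $k\in\pi\Z^d$. That last case is excluded by the current identity of Tao and Yang \cite[Lemma 2.2]{TY}, which we adapt to \eqref{E:L} in Lemma \ref{L:TY}.

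Section \ref{S:floquet} contains a matrix version of the reduction used in \cite{KR}. Theorem \ref{T:every} is proved in Section \ref{S:asympt}, and Theorems \ref{T:morse} and \ref{T:main} in Section \ref{S:generic}. Some comments are collected in Section \ref{S:remarks}.

\section{Floquet reduction to a matrix integral}\label{S:floquet}

\subsection{Floquet transform}

We use the transform $\hat f(k,x)=\sum_{\g\in\Z^d}f(x+\g)e^{-ik\cdot(x+\g)}$ and the measure $d'k=(2\pi)^{-d}dk$. The following standard facts can be found in \cite{Ku}:
\[
(f_1,f_2)=\int_{\T^*}(\hat f_1(k),\hat f_2(k))_{L^2(\T)}\dn k,\qquad
f(x)=\int_{\T^*}e^{ik\cdot x}\hat f(k,x)\dn k,
\]
and $\widehat{Lf}(k)=L(k)\hat f(k)$. Suppose that $T(k)$ is a bounded family of operators in $L^2(\T)$ and that $e^{ik\cdot x}T(k)e^{-ik\cdot x}$, acting on the cube $K=[0,1)^d$, is $2\pi\Z^d$-periodic in $k$. Then $\widehat{Tf}(k)=T(k)\hat f(k)$ defines an operator in $L^2(\R^d)$. After translating the cubes back to $K$, the inversion formula gives
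\begin{equation}\label{E:blocks}
1_{K+\g}\,T\,1_{K+\g'}=\int_{\T^*}e^{ik\cdot(\g-\g')}\,e^{ik\cdot x}T(k)e^{-ik\cdot x}\dn k .
\end{equation}

\subsection{The effective Hamiltonian}\label{SS:frames}

We keep track of the potential here, since this is needed in Section \ref{S:generic}. Let $E_0$ be an eigenvalue of $L(k_0)+V_0$ of multiplicity $m$. We regard an orthonormal basis of the eigenspace as an isometry $\Phi_0:\C^m\to L^2(\T)$. The Riesz projector $P(k,V)$ of $L(k)+V$ for a small circle around $E_0$ has rank $m$ and is real analytic near $(k_0,V_0)$ in $\R^d\times X$ (see \cite{Kato}). Put
\[
\Phi(k,V)=P\Phi_0(\Phi_0^*P\Phi_0)^{-1/2},\qquad M(k,V)=\Phi^*(L(k)+V)\Phi .
\]
Thus $\Phi=(\vp_1,\dots,\vp_m)$ is an analytic orthonormal frame of the range of $P$. The eigenvalues of the analytic Hermitian matrix $M$ are those of $L(k)+V$ inside the circle. We call these data a \textbf{chart of rank $m$}. If $V$ is smooth, then $\Phi$ is smooth in $(k,x)$ by elliptic regularity.

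At a point where $M=E$ is scalar, we have $(L(k)+V-E)\Phi=0$. Differentiating $M-E=\Phi^*(L(k)+V-E)\Phi$ at such a point, we get
\begin{equation}\label{E:FH}
\nabla_kM=\Phi^*\,\nabla_kL(k)\,\Phi,\qquad \p_WM=\Phi^*W\Phi .
\end{equation}
Here and below, $\p_W$ is the derivative with respect to $V$ in the direction $W\in X$. Until Section \ref{S:generic} we set $V=0$.

\begin{lemma}\label{L:edge}
Let $E$ be an edge and $k_0\in F$. In the chart centered at $(k_0,E)$, one has $s(M(k)-E)\geq0$ near $k_0$, and
\begin{equation}\label{E:h}
M(k_0+\xi)-E=h(\xi)+O(|\xi|^3),
\end{equation}
where the entries of $h$ are quadratic forms. In particular, $(k_0,E)$ is stationary. The edge is elliptic if and only if, for each $k_0\in F$, the matrix $h(\xi)$ is invertible for all real $\xi\neq0$.
\end{lemma}

\begin{proof}
The eigenvalues of $s(M(k)-E)$ are small and avoid $(-\delta,0)$, so they are non-negative. Since this matrix vanishes at $k_0$, so does its gradient. This gives \eqref{E:h} and, by \eqref{E:FH}, stationarity.

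Near $k_0$, the least eigenvalue of $s(M(k)-E)$ equals $\dist(E,\sigma(L(k)))$. It is bounded below by a positive multiple of $|k-k_0|^2$ exactly when $sh(\xi)>0$ for $\xi\neq0$. If this holds at each point of the compact set $F$, then $F$ is discrete and hence finite. Away from $F$, the required lower bound follows by continuity.
\end{proof}

\subsection{The singular part of the resolvent}\label{SS:sing}

Let $d\geq3$ and let the edge be elliptic. For each $k_\nu\in F$, take a chart $P_\nu(k),\Phi_\nu(k),M_\nu(k)$ with $\Phi_\nu(k_\nu)=\Phi_\nu$. Choose $\chi\in C_0^\infty(\R^d)$, equal to $1$ near $0$, with sufficiently small support. Put
\[
\Pi(k)=\sum_\nu\chi(k-k_\nu)P_\nu(k),\qquad T_\e(k)=(L(k)-E+s\e)^{-1}(1-\Pi(k)),
\]
extending $\Pi$ in $k$ with the periodicity required in \eqref{E:blocks}. Near $k_\nu$, the operator $T_\e(k)$ is the resolvent on the range of $1-P_\nu(k)$, where there is no spectrum close to $E$. Away from $F$, the whole resolvent is regular at $\e=0$. So $T_\e(k)$ is smooth in $(k,\e)$ up to $\e=0$, and $T_\e\to T_0$ in the operator norm of $L^2(\R^d)$.

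The remaining part $R_\e\Pi$ of the resolvent has the kernel
\begin{equation}\label{E:reduced}
\sum_\nu\int e^{ik\cdot(x-y)}\chi(k-k_\nu)\,\Phi_\nu(k,x)\,(M_\nu(k)-E+s\e)^{-1}\Phi_\nu(k,y)^*\dn k .
\end{equation}
By Lemma \ref{L:edge}, the integrands are bounded by $C|k-k_\nu|^{-2}$, which is integrable. Hence \eqref{E:reduced} converges uniformly in $x,y$ to its value at $\e=0$, the \textbf{reduced Green's function} $G_0(x,y)$. We conclude that $G$ exists and $G=G_0+r$, where $r$ is the Schwartz kernel of $T_0$.

\section{Behavior of the Green's function at infinity}\label{S:asympt}

\subsection{Expansion of the reduced Green's function}

This step is standard Fourier analysis. Write $\check u(z)=\int e^{iz\cdot\xi}u(\xi)\dn\xi$.

\begin{lemma}\label{L:symbol}
Let $u\in C^\infty(\R^d\setminus0)$ have bounded support and satisfy $|\p^\alpha u(\xi)|\leq C_\alpha|\xi|^{\mu-|\alpha|}$ for all $\alpha$, where $\mu>-d$. Then $|\check u(z)|\leq C|z|^{-d-\mu}$, with $C$ controlled by finitely many $C_\alpha$.
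\end{lemma}

\begin{proof}
The part $\chi(|z|\xi)u(\xi)$ has $L^1$-norm $O(|z|^{-d-\mu})$. In the other part we integrate by parts $n>d+\mu$ times in the direction of $z$. This gives the bound $C|z|^{-n}\int_{|\xi|\geq c_0/|z|}|\xi|^{\mu-n}d\xi=O(|z|^{-d-\mu})$.
\end{proof}

\begin{prop}\label{P:reduced}
The function $G_0$ has the expansion described in part 2 of Theorem \ref{T:every}.
\end{prop}

\begin{proof}
Fix $\nu$ and put
\[
\Theta(\xi)=\Phi_\nu(k_\nu+\xi,x)\,(M_\nu(k_\nu+\xi)-E)^{-1}\Phi_\nu(k_\nu+\xi,y)^*,
\]
with $x,y\in\T$ as parameters. The $\nu$-th term of $G_0$ is $e^{ik_\nu\cdot z}(\chi\Theta)\check{\ }(z)$ at $z=x-y$.

In polar coordinates $\xi=t\omega$, the matrix $t^{-2}(M_\nu(k_\nu+t\omega)-E)$ is smooth and invertible up to $t=0$, where it equals $h_\nu(\omega)$. So $t^2\Theta(t\omega)$ is smooth in $(t,\omega,x,y)$, and Taylor's formula in $t$ gives
\[
\Theta=\sum_{n<N}\Theta_n+\widetilde\Theta_N,\qquad |\p_\xi^\alpha\widetilde\Theta_N|\leq C_\alpha|\xi|^{N-2-|\alpha|}.
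\]
Here $\Theta_n$ is smooth for $\xi\neq0$ and homogeneous of degree $n-2>-d$, and $\Theta_0=\Phi_\nu(x)h_\nu(\xi)^{-1}\Phi_\nu(y)^*$.

Define $G_{\nu,n}=\check\Theta_n$. It is homogeneous of degree $2-d-n$ and smooth for $z\neq0$ \cite[Theorems 7.1.16 and 7.1.18]{Ho}. The function $(1-\chi)\Theta_n$ is smooth and its derivatives of high order are integrable, so its inverse Fourier transform decays faster than any power of $|z|$. By Lemma \ref{L:symbol}, the term $\chi\widetilde\Theta_N$ contributes $O(|z|^{2-d-N})$.

Derivatives in the parameters $x,y$ preserve all these bounds, while a derivative in $z$ multiplies the integrand by a component of $i\xi$. Hence the derivatives of the remainder obey the same estimate.
\end{proof}

\subsection{The full Green's function}

\begin{lemma}\label{L:rest}
The kernel $r(x,y)$ and all its derivatives are $O(|x-y|^{-N})$ for every $N$ as $|x-y|\to\infty$.
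\end{lemma}

\begin{proof}
Since $T_0(k)$ is smooth, \eqref{E:blocks} shows that $\|1_{K+\g}T_0\,1_{K+\g'}\|$ decays rapidly in $|\g-\g'|$. Multiply $r$ by fixed cut-off functions in $x$ and in $y$, translated to the points $\g$ and $\g'$. The Fourier transform of the product consists of matrix elements of $T_0$ between localized exponentials, so it is $O(|\g-\g'|^{-N})$ uniformly. The same bound therefore holds for the norm of the product in $H^{-d-1}(\R^{2d})$.

On test functions, $(L-E)T_0=T_0(L-E)=1-\Pi$. Thus, for $x\neq y$,
\[
(L_x+L_y^{t}-2E)\,r(x,y)=-2\Pi(x,y),
\]
where $L^t$ is the transpose of $L$. The kernel $\Pi(x,y)$ is given by \eqref{E:reduced} with the inverse matrix omitted, so it is smooth and decays rapidly with all its derivatives. The operator on the left is elliptic in $\R^{2d}$ and has periodic coefficients. Interior elliptic estimates, whose constants do not depend on $\g,\g'$, now give the claim.
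\end{proof}

Section \ref{SS:sing}, Proposition \ref{P:reduced} and Lemma \ref{L:rest} prove part 2 of Theorem \ref{T:every}, and with it the sufficiency in part 1.

\subsection{Necessity of the ellipticity condition}

Now let $E$ be an arbitrary edge, and suppose that $G$ exists and is $O(|x-y|^{2-d})$. Take $k_0\in F$, a chart of rank $m$ centered at $(k_0,E)$, and a unit vector $\zeta\in\C^m$. Choose $f\in C_0^\infty(\R^d)$ such that
\[
(\hat f(k_0),\Phi(k_0)\zeta)=\int_{\R^d}f(x)\,\overline{e^{ik_0\cdot x}\Phi(k_0,x)\zeta}\,dx\neq0 .
\]
Consider on $\T^*$ the real function
\[
u_\e(k)=\big((s(L(k)-E)+\e)^{-1}\hat f(k),\hat f(k)\big).
\]
The negative spectrum of $s(L(k)-E)+\e$ lies below $-\delta/2$, so $u_\e\geq-C$. Moreover,
\[
\int_{\T^*}u_\e(k)e^{ik\cdot\g}\dn k=s\,(R_\e f,f(\cdot-\g))\longrightarrow\beta_\g,\qquad |\beta_\g|\leq C(1+|\g|)^{2-d}.
\]
The case $\g=0$, together with $u_\e\geq-C$, shows that $u_\e$ stays bounded in $L^1$ as $\e\to0$. Hence, for any smooth real function $w=\sum w_\g e^{ik\cdot\g}$,
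\begin{equation}\label{E:upper}
\lim_{\e\to0}\int_{\T^*}w\,u_\e\dn k=\sum_\g w_\g\beta_\g .
\end{equation}

On the other hand, $(B^{-1}\zeta',\zeta')\geq|(\zeta',\zeta)|^2/(B\zeta,\zeta)$ for any positive matrix $B$. We apply this with $B=s(M(k)-E)+\e$ and $\zeta'=\Phi(k)^*\hat f(k)$. The range of $1-P(k)$ contributes at least $-C$ to $u_\e$. Thus, for small $\xi$ and some $c_0>0$,
\begin{equation}\label{E:lower}
u_\e(k_0+\xi)\geq\frac{c_0}{\mu(\xi)+\e}-C,\qquad \mu(\xi):=s\big((M(k_0+\xi)-E)\zeta,\zeta\big)\geq0 .
\end{equation}

Suppose that the edge is not elliptic. By Lemma \ref{L:edge}, we can choose $k_0$, $\zeta$ and a unit vector $v\in\R^d$ with $h(v)\zeta=0$. Use orthonormal coordinates $\xi=(\xi_1,\xi')$ whose first axis is $v$. The quadratic form $s(h(\xi)\zeta,\zeta)$ is non-negative and vanishes at $v$, so $\mu(\xi)\leq C(|\xi'|^2+|\xi|^3)$. Fix a non-negative $w^0\in C_0^\infty(\R^d)$ with $\int w^0\dn\xi=1$. For small $t>0$, define $w$ on $\T^*$ by
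\[
w(k_0+\xi)=t^{1-3d}\,w^0(\xi_1/t^2,\xi'/t^3).
\]
This function has integral $1$, and $\mu\leq Ct^6$ on its support. By \eqref{E:lower}, the left side of \eqref{E:upper} is at least $c_1t^{-6}-C$, where $c_1>0$.

In the same coordinates, $|w_\g|\leq C(1+t^2|\g_1|+t^3|\g'|)^{-3}$. So the right side of \eqref{E:upper} is at most
\[
C\int_{\R^d}\frac{|z|^{2-d}\,dz}{(1+t^2|z_1|+t^3|z'|)^3}
=Ct^{-6}\int_{\R^d}\frac{|z|^{2-d}\,dz}{(1+|z_1|/t+|z'|)^3}.
\]
This is $o(t^{-6})$ by dominated convergence, a contradiction.

Finally, suppose that $G=o(|x-y|^{2-d})$, so that $\beta_\g=o(|\g|^{2-d})$. Take any $k_0$ and $\zeta$, and put $w(k_0+\xi)=t^{-d}w^0(\xi/t)$. Since $\mu(\xi)\leq C|\xi|^2$, the left side of \eqref{E:upper} is at least $c_1t^{-2}-C$. The right side is at most $C\sum|\beta_\g|(1+t|\g|)^{-3}=o(t^{-2})$, which is again impossible. Theorem \ref{T:every} is proved. \qed

\section{Generic structure of the dispersion relation}\label{S:generic}

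\subsection{Thin sets and persistent solutions}\label{SS:thin}

Let $e_1,e_2,\dots$ be the real trigonometric system on $\T$. Its span is dense in $X$. Hence a hypersurface $\{u=0,\ du\neq0\}$ is the union of the locally closed sets $\{u=0,\ \p_{e_n}u\neq0\}$. The $n$-th of these meets each line parallel to $e_n$ in a discrete set. It is therefore nowhere dense in $C^\infty(\T,\R)$. By Fubini's theorem, it also has probability zero for any almost surely uniformly convergent series $\sum\omega_ne_n$ with independent, absolutely continuous $\omega_n$. This justifies the claims about thin sets made in the Introduction.

Let $\Omega\subset X\times\R^n$ be open and let $f:\Omega\to\R$ be real analytic. A \textbf{persistent solution} of $f=0$ is an analytic map $V\mapsto z(V)$, defined on a non-empty open subset of $X$, whose graph lies in the zero set of $f$. For $n=0$ this means that $f$ vanishes on a non-empty open set. The next lemma rests on the familiar stratification of a zero set by the order of vanishing (see, e.g., \cite{Mi}).

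\begin{lemma}\label{L:select}
If $f=0$ has no persistent solution, then the projection of $\{f=0\}$ to $X$ is thin.
\end{lemma}

\begin{proof}
We use induction on $n$. Let $n=0$ and $f(V_0)=0$. The Taylor series of $f$ at $V_0$ is not zero, so $\p_{e_{i_1}}\cdots\p_{e_{i_l}}f(V_0)\neq0$ for some indices. Take $l\geq1$ minimal. Then $V_0$ lies on the hypersurface defined by $u=\p_{e_{i_2}}\cdots\p_{e_{i_l}}f$. There are countably many such functions $u$.

Let $n\geq1$ and $f(V_0,z_0)=0$. If $f(V_0,\cdot)$ vanishes near $z_0$, then $f(V_0,z_1)=0$ for some $z_1\in\mathbb Q^n$. Such $V_0$ form a thin set, by the case $n=0$ applied to each function $f(\cdot,z_1)$.

Otherwise, $(V_0,z_0)$ belongs to one of the countably many sets $\{\p_z^\alpha f=0,\ \p_{z_i}\p_z^\alpha f\neq0\}$. By the analytic implicit function theorem and the separability of $X$, each of them is covered by countably many analytic graphs $z_i=Z(V,z')$ lying in $\Omega$, where $z'\in\R^{n-1}$. The restriction of $f$ to such a graph is an analytic function of $(V,z')$. It has no persistent solution, since that would give one for $f$. The induction hypothesis finishes the proof.
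\end{proof}

\subsection{Density and current}

In this subsection and the next one, the potential is smooth and is included in $L$. We use the unique continuation theorem \cite{Ar}: a solution of $(L-E)\psi=0$ in $\R^d$ that vanishes on a ball is zero. To a solution $\psi\not\equiv0$ we attach its \textbf{density} and \textbf{current}
\[
\rho=|\psi|^2,\qquad j=a\big(\im(\bar\psi\nabla\psi)+b\rho\big).
\]
The open set $\{\rho>0\}$ is dense. Taking the imaginary part of $\bar\psi(L-E)\psi=0$ gives $\dv j=0$.

\begin{lemma}\label{L:phase}
Let $\psi_1,\psi_2$ be non-zero solutions of $(L-E)\psi=0$ with the same density.
\begin{enumerate}
\item If $j_1=j_2$ on a ball, then $\psi_2$ is a constant multiple of $\psi_1$.
\item If $j_1=-j_2$ everywhere, then $b=0$ and $\psi_2$ is a constant multiple of $\bar\psi_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a ball where $\rho>0$, write $\psi_l=\sqrt\rho\,e^{i\theta_l}$. Then $j_l=\rho a(\nabla\theta_l+b)$. In the first case, $\theta_1-\theta_2$ is constant on some such ball, and unique continuation applies.

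In the second case, $2b=-\nabla(\theta_1+\theta_2)$ on every such ball. So $b\cdot dx$ is closed on a dense set, and hence everywhere. By our convention, $b=0$. Then $\bar\psi_1$ is a solution with the current $-j_1=j_2$, and part 1 applies.
\end{proof}

Let $\lam(k)$ be a simple eigenvalue of $L(k)$ for $k$ in an open set, with a normalized eigenfunction $\vp_k$ depending analytically on $k$. We denote by $\rho_k,j_k$ the density and current of $e^{ik\cdot x}\vp_k$. They are periodic in $x$. For $v\in\R^d$ we write $\p_v=v\cdot\nabla_k$. Put $\cL=L(k)-\lam(k)$, and let $S_k=(\cL+P)^{-1}-P$ be the reduced resolvent, so that $S_k\cL=1-P$. By \eqref{E:FH} and second order perturbation theory \cite{Kato},
\begin{equation}\label{E:var}
\nabla_k\lam=2\int_\T j_k,\qquad \p_W\lam=\int_\T W\rho_k,\qquad \p_W^2\lam=-2q_k(W),
\end{equation}
where $q_k(W)=(S_k(W\vp_k),W\vp_k)$.

For $-\Delta+V$, the following lemma is in essence \cite[Lemma 2.2]{TY}. We follow the proof given there, with a different cut-off near the nodal set.

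\begin{lemma}\label{L:TY}
Suppose that at some $k$ one has $\nabla_k\lam=0$ and $\p_v\rho_k\equiv0$, where $v\neq0$. Put $J=\p_vj_k$.
\begin{enumerate}
\item The set $\{J\neq0\}$ is dense.
\item If also $\p_v^2\rho_k\equiv0$, then $\p_v^2\lam>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\vp=\vp_k$ and $\dot\vp=\p_v\vp_k$. Since $\re(\bar\vp\dot\vp)=0$, on the set $\{\vp\neq0\}$ we have $\dot\vp=ip\vp$ with a smooth real periodic function $p$. Differentiating the current gives
\begin{equation}\label{E:J}
J=a\big(\im(\bar{\dot\vp}\nabla\vp+\bar\vp\nabla\dot\vp)+v\rho\big),\qquad J=\rho a(\nabla p+v)\ \text{ on }\{\vp\neq0\}.
\end{equation}

If $J$ vanishes on a ball, then $p+v\cdot x$ equals a constant $C_0$ on a smaller ball. The function
\[
\p_v(e^{ik\cdot x}\vp_k)-iC_0e^{ik\cdot x}\vp=e^{ik\cdot x}\big(\dot\vp+i(v\cdot x-C_0)\vp\big)
\]
vanishes there. It is annihilated by $L-\lam$, because $\p_v\lam=0$. So it vanishes in $\R^d$. This is impossible, since $\dot\vp$ is bounded and $(v\cdot x-C_0)\vp$ is not. Part 1 follows.

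At a zero of $\vp$ one has $\p_v^2\rho=2|\dot\vp|^2$. Under the hypothesis of part 2, both $\dot\vp$ and $J$ therefore vanish on $\{\vp=0\}$. By compactness, the supremum $\omega(\e)$ of $|\dot\vp|$ over $Z_\e=\{x\in\T:|\vp|\leq2\e\}$ tends to zero with $\e$.

For a smooth real function $u$ on $\T$, integrate $\Delta u$ against the truncation of $u$ at the levels $\pm t$. This gives $\int_{|u|<t}|\nabla u|^2\leq t\|\Delta u\|_{L^1}$. Applying it to $\re\vp$ and $\im\vp$, we get $\int_{Z_\e}|\nabla\vp|^2\leq C\e$. Let $\kappa_\e=\kappa(|\vp|/\e)$, where $\kappa$ is smooth and non-decreasing, equals $0$ on $[0,1]$, and equals $1$ on $[2,\infty)$. By \eqref{E:J},
\[
\int_\T|J|\,|\nabla\kappa_\e|\leq\frac C\e\int_{Z_\e}\big(\omega(\e)|\nabla\vp|^2+\e|\nabla\vp|\big)\leq C\big(\omega(\e)+\sqrt\e\big)\to0 .
\]
Since $\dv J=0$, the field $J$ is orthogonal to the gradient of the smooth periodic function $\kappa_\e N\arctan(p/N)$. For fixed $N$ and $\e\to0$, this yields
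\[
\int_\T\frac{\kappa_\e\,J\cdot(\nabla p+v)}{1+p^2/N^2}=\int_\T\frac{\kappa_\e\,J\cdot v}{1+p^2/N^2}+o(1).
\]
The integrand on the left is non-negative by \eqref{E:J}. Let $\e\to0$ and then $N\to\infty$, using monotone convergence on the left and dominated convergence on the right. With \eqref{E:var} we obtain
\[
\int_{\{\vp\neq0\}}\rho\,a(\nabla p+v)\cdot(\nabla p+v)=\int_\T J\cdot v=\tfrac12\p_v^2\lam .
\]
The left side is positive by part 1.
\end{proof}

\subsection{Recovering the current from the second variation}

Fix $k_0$ and a ball $O\subset\R^d$ of radius less than $1/4$ such that $\rho_{k_0}>0$ on $\overline O$. For a real $\eta\in C_0^\infty(O)$, a vector $\xi\in\R^d\setminus0$, a number $\tau\geq1$ and $k$ near $k_0$, set
\[
f_\tau=\eta\cos(\tau\xi\cdot x),\qquad A_k=-\dv(\rho_ka\nabla),\qquad W_{k,\tau}=\rho_k^{-1}A_kf_\tau .
\]
We regard $f_\tau$ and $W_{k,\tau}$ as functions on $\T$. Note that $A_k$ and $W_{k,\tau}$ depend on the Bloch wave \emph{only through its density}. For every fixed smooth $u$, integration by parts shows that
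\begin{equation}\label{E:osc}
\|W_{k,\tau}\|_X=O(\tau^2),\qquad\int_\T W_{k,\tau}\,u=O(\tau^{-N})\quad\text{for all }N.
\end{equation}

\begin{prop}\label{P:response}
As $\tau\to\infty$,
\begin{equation}\label{E:response}
q_k(W_{k,\tau})-(A_kf_\tau,f_\tau)\longrightarrow2\int_O\frac{\eta^2\,(j_k\cdot\xi)^2}{\rho_k\,(a\xi\cdot\xi)}\,dx .
\end{equation}
The convergence holds in $C^1$ with respect to $k$ near $k_0$.
\end{prop}

\begin{proof}
We drop the subscripts $k$ and $\tau$. Since $\cL\vp=0$,
\[
\cL(f\vp)=-\vp\dv(a\nabla f)-2i\nabla f\cdot a(D+b+k)\vp .
\]
Also, $\bar\vp\,a(D+b+k)\vp=j-\frac i2a\nabla\rho$. Therefore $\bar\vp\,\cL(f\vp)=Af-2i\,j\cdot\nabla f$, that is,
\[
W\vp=\cL(f\vp)+iY\vp,\qquad Y:=2\rho^{-1}j\cdot\nabla f .
\]
We insert this into $q(W)$ and use $S\cL=1-P$:
\[
q(W)=(f\vp,\cL(f\vp))+2\re\big((1-P)(f\vp),iY\vp\big)+q(Y).
\]
The first term is real, so it equals $\re\int f(Af+2i\,j\cdot\nabla f)=(Af,f)$. The second term vanishes, because $(1-P)(f\vp)=(f-\int f\rho)\vp$ and both $f$ and $Y$ are real. We arrive at the exact identity
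\begin{equation}\label{E:identity}
q(W)-(Af,f)=q(Y).
\end{equation}

It remains to find the limit of $q(Y)$. Put $u=2\eta\rho^{-1}(j\cdot\xi)\vp$. Then
\[
Y\vp=-\tau u\sin(\tau\xi\cdot x)+2\rho^{-1}(j\cdot\nabla\eta)\,\vp\cos(\tau\xi\cdot x).
\]
An amplitude supported in $O$ and bounded in $C^1$, multiplied by $e^{\pm i\tau\xi\cdot x}$, is $O(\tau^{-1})$ in $H^{-1}(\T)$. Thus $Y\vp$ is bounded in $H^{-1}$. For the same reason, the function
\[
w=-\tau^{-1}(a\xi\cdot\xi)^{-1}u\sin(\tau\xi\cdot x)
\]
satisfies $Y\vp-\cL w=O(\tau^{-1})$ in $H^{-1}$. Since $S:H^{-1}\to H^1$ is bounded,
\[
q(Y)=(w,\cL w)+o(1)=\int_O\frac{|u|^2\sin^2(\tau\xi\cdot x)}{a\xi\cdot\xi}\,dx+o(1)\longrightarrow\frac12\int_O\frac{|u|^2}{a\xi\cdot\xi}\,dx .
\]
As $|u|^2=4\eta^2(j\cdot\xi)^2/\rho$, this proves \eqref{E:response} for each $k$.

The $k$-derivatives of $Y\vp$ have the same form as $Y\vp$, so they too are bounded in $H^{-1}$ uniformly in $\tau$. The operator $S_k:H^{-1}\to H^1$ is smooth in $k$. Hence the functions \eqref{E:identity} are bounded in $C^2$ near $k_0$, uniformly in $\tau$. The Arzel\`a--Ascoli theorem upgrades the pointwise convergence to convergence in $C^1$.
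\end{proof}

\subsection{Proof of Theorem \ref{T:morse}}

Consider the triples $(k,V,E)$ for which $E$ is an eigenvalue of $L(k)+V$ of multiplicity exactly $m$. By separability, they are covered by countably many charts of rank $m$, and at each of them the matrix $M$ of the chart equals $E$. In these charts, we describe the failure of each assertion by an analytic equation $f=0$. By Lemma \ref{L:select}, it suffices to show that the equation has no persistent solution.

\subsubsection{Multiple eigenvalues}

This is the usual splitting argument; compare \cite{Uh,KlR}. In a chart of rank $m\geq2$ take, with Hilbert--Schmidt norms,
\[
f(V,k)=\|M-m^{-1}\tr M\|^2+\|\nabla_kM\|^2 .
\]
By \eqref{E:FH}, $f$ vanishes at the stationary points of multiplicity $m$. Let $k(V)$ be a persistent solution. Then $M(k(V),V)$ is scalar for all $V$ in an open set, and so is its derivative in any direction $W$. Since $\nabla_kM=0$, this derivative is $\Phi^*W\Phi$. As $W$ is arbitrary, $|\vp_1|^2=|\vp_2|^2$ and $\vp_1\bar\vp_2=0$ almost everywhere. This contradicts $\|\vp_1\|=1$ and proves assertion 1. From now on we only need charts of rank one, where we write $M=\lam$.

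\subsubsection{Degenerate critical points}

Take
\[
f(V,k,v)=|\nabla_k\lam|^2+|(\nabla_k^2\lam)v|^2+(|v|^2-1)^2 .
\]
Suppose that $(k(V),v(V))$ is a persistent solution on an open ball $U\subset X$. Denote its derivatives at $V$ by $k'(W)$ and $v'(W)$. These are bounded linear functions of $W\in X$.

Differentiate $\nabla_k\lam(k(V),V)=0$ in the direction $W$ and take the scalar product with $v$. Since $(\nabla_k^2\lam)v=0$, we obtain
\begin{equation}\label{E:first}
v(V)\cdot(\nabla_k\p_W\lam)(k(V),V)=0\qquad\text{for all }V\in U,\ W\in X.
\end{equation}
Fix a smooth $V\in U$, and put $k=k(V)$ and $v=v(V)$. By \eqref{E:var}, identity \eqref{E:first} says that $\p_v\rho_k\equiv0$. Differentiating \eqref{E:first} once more in the same direction $W$ gives
\begin{equation}\label{E:second}
2(\p_vq_k)(W)=v'(W)\cdot\int_\T W\,\nabla_k\rho_k+k'(W)\cdot\int_\T W\,\nabla_k\p_v\rho_k .
\end{equation}

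Now put $W=W_{k,\tau}$. By \eqref{E:osc}, the right side of \eqref{E:second} tends to zero as $\tau\to\infty$. Because $\p_v\rho_k\equiv0$, we have $\p_vA_k=0$ and $\p_vW_{k,\tau}=0$ at our point $k$. So $(\p_vq_k)(W_{k,\tau})$ is exactly the $\p_v$-derivative of the left side of \eqref{E:response}. Proposition \ref{P:response} yields
\[
\int_O\frac{\eta^2\,(j_k\cdot\xi)(J\cdot\xi)}{\rho_k\,(a\xi\cdot\xi)}\,dx=0,\qquad J=\p_vj_k .
\]
Here $O$, $\eta$ and $\xi$ are arbitrary. Hence, at each point of $\{\rho_k>0\}$, the product of the linear forms $j_k\cdot\xi$ and $J\cdot\xi$ is identically zero, so one of them is zero. By part 1 of Lemma \ref{L:TY}, $j_k$ vanishes on a dense set, and thus everywhere.

Apply part 2 of Lemma \ref{L:phase} with $\psi_1=\psi_2=e^{ik\cdot x}\vp_k$. For a magnetic operator this is already a contradiction. For $b=0$ it shows that the Bloch wave is proportional to its conjugate, and so $k(V)\in\pi\Z^d$.

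This holds for all smooth $V\in U$, which are dense in $U$. By continuity, $k(V)$ is constant. Now differentiate $v\cdot(\nabla_k^2\lam)v=0$ in the direction $W$, at a smooth $V$. Since $k'=0$ and $(\nabla_k^2\lam)v=0$, we get $\int W\,\p_v^2\rho_k=0$ for all $W$. Thus $\p_v^2\rho_k\equiv0$, and part 2 of Lemma \ref{L:TY} gives $\p_v^2\lam>0$. This contradicts $(\nabla_k^2\lam)v=0$ and proves assertion 2.

\subsubsection{Equal critical values}

Take two charts of rank one, possibly equal, with the eigenvalues $\lam^{(1)},\lam^{(2)}$. Consider
\begin{multline*}
f(V,k_1,k_2)=|\nabla_k\lam^{(1)}(k_1,V)|^2+|\nabla_k\lam^{(2)}(k_2,V)|^2\\
+\big(\lam^{(1)}(k_1,V)-\lam^{(2)}(k_2,V)\big)^2
\end{multline*}
on the open set where $k_1-k_2\notin2\pi\Z^d$ and, if $b=0$, also $k_1+k_2\notin2\pi\Z^d$.

Suppose that $(k_1(V),k_2(V))$ is a persistent solution. The two functions $E_l(V)=\lam^{(l)}(k_l(V),V)$ then coincide on an open set. Fix a smooth $V$ in it, and let $\psi_l,\rho_l,j_l,q_l$ correspond to the two Bloch waves. Since the points $k_l(V)$ are critical, \eqref{E:var} gives
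\[
\p_WE_l=\int_\T W\rho_l,\qquad\p_W^2E_l=-2q_l(W)+k_l'(W)\cdot\int_\T W\,\nabla_k\rho_l .
\]
The first formula shows that $\rho_1=\rho_2=:\rho$. So the operator $A$ and the potentials $W_\tau$ of Proposition \ref{P:response} are the same for both waves. The second formula and \eqref{E:osc} show that $q_1(W_\tau)-q_2(W_\tau)\to0$.

By Proposition \ref{P:response}, $(j_1\cdot\xi)^2=(j_2\cdot\xi)^2$ on $\{\rho>0\}$ for all $\xi$. Thus $j_1=\pm j_2$ at each point of this set. The waves $\psi_1,\psi_2$ solve the same equation and have different quasimomenta, so they are not proportional. By part 1 of Lemma \ref{L:phase}, the open set $\{j_1\neq j_2\}$ is dense. Hence $j_1=-j_2$ everywhere. Part 2 of the same lemma gives $b=0$ and $k_1+k_2\in2\pi\Z^d$, which was excluded. This proves assertion 3 and Theorem \ref{T:morse}. \qed

\subsection{Proof of Theorem \ref{T:main}}

Let $V$ be smooth and lie outside the thin set of Theorem \ref{T:morse}, and let $E$ be an edge of $L+V$. By Lemma \ref{L:edge}, $(k,E)$ is stationary for every $k\in F$. Assertion 3, together with the symmetry $F=-F$ when $b=0$, gives the description of $F$.

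By assertion 1, $E$ is a simple eigenvalue at each point of $F$. The band functions are even when $b=0$, so in all cases only one of them attains $E$. The matrix $H$ is non-negative by Lemma \ref{L:edge} and invertible by assertion 2. This proves part 1.

In particular, the edge is elliptic, with $h(\xi)=\frac s2\,\xi\cdot H\xi$. The inverse Fourier transform of $|\xi|^{-2}$ is $\frac14\pi^{-d/2}\Gamma(\frac d2-1)|z|^{2-d}$, so that of $h^{-1}$ is $g_H$. If $b=0$, the point $-k_0$ carries the Bloch wave $\bar\psi$ and the same matrix $H$. Part 2 now follows from Theorem \ref{T:every}. \qed

\section{Final remarks}\label{S:remarks}

\begin{itemize}
\item The exceptional set in Theorem \ref{T:main} cannot be dropped. Shterenberg \cite{Sh} constructed a magnetic operator with a degenerate lower edge. Uniqueness can fail as well: for a separable potential $V_0(x_1)+\dots+V_0(x_d)$ with sufficiently deep wells, the upper edge of the first gap is attained at the $d$ points $(0,\dots,\pi,\dots,0)$.
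\item At a non-elliptic edge, Theorem \ref{T:every} rules out the Newtonian bound. It does not describe the behavior that replaces it.
\item Theorem \ref{T:morse} applies to saddle points and to local extrema inside the spectrum, for all bands and without smallness of the potential. It says nothing about band crossings that are not stationary, such as conical points.
\item Only the electric potential is perturbed, and the lattice is kept fixed. Since $a$ is arbitrary, a linear change of variables gives the same results for any lattice of periods.
\item Lemma \ref{L:select} uses the separability of $X$. Our results are thus stated for continuous or smooth potentials, and do not formally include the $L^\infty$ statement of \cite{TY}.
\end{itemize}

\end{document}
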